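\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Global regularity for an energy supercritical sigma model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35L71, 35B65, 35A02, 58J45}
\keywords{wave maps; supercritical equations; global solutions; uniqueness}


\begin{abstract}
We prove large data global regularity and scattering for corotational wave maps in $3+1$ dimensions, where the energy is supercritical, for an explicit class of curved targets. The class contains the paraboloid, as well as manifolds of negative curvature. In every space dimension $d\geq 3$, we show that the Cauchy problem for such targets is globally well-posed in the energy space, although singularities can form when $d\geq 8$.
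\end{abstract}

\maketitle

\section{Introduction}

A classical field theory makes predictions only for as long as its equations determine the field. The usual guarantee is conservation of energy. When it costs a definite amount of energy to squeeze a configuration into a small region, one can hope to show that no squeezing takes place. When the cost tends to zero with the size of the region, the theory is called supercritical, and the energy says almost nothing about short distances.

The nonlinear $\sigma$ model in three space dimensions, whose solutions are known as wave maps, is the basic geometric example. For maps into $\mathbb{S}^3$, smooth data can collapse to a point in finite time \cite{Sh,TS}, and weak solutions of finite energy need not be unique \cite{Sh,SZ2}. Both phenomena occur already for corotational (equivariant) maps.

There are two well-known attempts to cure this by adding a term to the action. The first is Skyrme's quartic term. It makes the equation quasilinear, but it also strengthens the energy at short distances, and the corotational problem is globally regular \cite{Li,Je}. The second, due to Adkins and Nappi \cite{AN}, couples the map to a vector meson and keeps the equation semilinear. Geba and Rajeev \cite{GR1,GR2} conjectured global regularity for that model. They proved that the energy does not concentrate and that the field is continuous at a first possible singularity. The remaining step of their program, from small energy to regularity, runs into the fact that the equation is still supercritical. Later work treats small data \cite{GNR}, or assumes that a scale-invariant norm stays bounded \cite{LR}.

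Behind this conjecture is a more basic question: can a semilinear $\sigma$ model in three space dimensions be regular for all large data, when its energy is supercritical? If so, something other than the energy must be controlling the solution.

It is natural to look for an answer in the geometry of the target. In two space dimensions, corotational maps into geodesically convex targets are globally regular \cite{SZ1}. In higher dimensions, the known large data results are mostly negative. Self-similar singularities exist for many targets with an equator \cite{SZ2,Ge} and, in high dimensions, for convex or negatively curved ones \cite{CST,DG,We}. The recent examples of blow-up for real defocusing wave equations \cite{CIP,SWZ} confirm that a favorable sign in the nonlinearity is not enough. On the positive side, there are small data theorems \cite{SZ2}, global solutions near special large ones \cite{Si,BD}, and a theorem of Dodson and Lawrie \cite{DL} which assumes an a priori bound.

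In this paper we give a positive answer to the question, in the corotational class. We find an explicit condition on the target under which all smooth data in three space dimensions have global smooth solutions. To our knowledge, this is the first such theorem for supercritical wave maps into a target which is not flat. We also show that, in every dimension, finite energy data determine the solution for all time, whether or not it stays smooth.

We should say at once what is not proved. Our targets are contractible, so they carry no topological solitons. The results do not apply to the Adkins--Nappi equation, and they do not settle the case of hyperbolic space.

\section{Main results}

We consider critical points of the action
\[
S\,=\,\frac12\int \langle\partial^\mu\phi,\partial_\mu\phi\rangle_N\,dx\,dt,\qquad \phi:\mathbb{R}^{d+1}\to N,\qquad d\geq 3,
\]
where:
\begin{itemize}
\item $N$ is $\mathbb{R}^d$ with the metric $du^2+g(u)^2d\omega^2$, written in polar coordinates;
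\item $g$ is smooth and odd, with $g'(0)=1$ and $g>0$ on $(0,\infty)$;
\item $\phi$ is corotational, i.e., $\phi(t,r,\omega)=(u(t,r),\omega)$.
\end{itemize}
The equation for $u$ is
\begin{equation}
u_{tt}-u_{rr}-\frac{d-1}{r}\,u_r+\frac{f(u)}{r^2}=0,\qquad f=(d-1)\,gg'.
\label{main}
\end{equation}
We call $u$ smooth if it extends to a smooth odd function of $r$. This is equivalent to the smoothness of $\phi$. The conserved energy is
\[
\mathcal{E}[u]=\int_0^\infty\left[\frac12\,(u_t^2+u_r^2)+\frac{d-1}{2}\,\frac{g(u)^2}{r^2}\right]r^{d-1}dr.
\]
The rescaling $u(t/L,r/L)$ preserves \eqref{main} and multiplies $\mathcal{E}$ by $L^{d-2}$. Hence the problem is supercritical for every $g$.

Our assumption on the target is that, for some $\nu\geq\frac{d-2}{2}$,
\begin{equation}
\nu^2\,\leq\,\frac{(d-2)^2}{4}+f'(u)\,\leq\,(\nu+1)^2\qquad\text{for all }u\in\mathbb{R}.
\tag{H}\label{H}
\end{equation}
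We say that \eqref{H} holds \emph{strictly} if the infimum and the supremum of the middle term both lie in the open interval $(\nu^2,(\nu+1)^2)$. In every dimension, the endpoint case $\nu=\frac{d-2}{2}$ of \eqref{H} is the condition
\begin{equation}
0\,\leq\,(g^2)''\,\leq\,2.
\tag{P}\label{P}
\end{equation}
Here the upper bound holds whenever $N$ has nonnegative curvature. For $d=3$, the lower bound says that the area of a geodesic sphere about the pole is a convex function of its radius.

Our main result is

\begin{theorem}\label{reg}
Let $d=3$. Assume that \eqref{P} holds, or that \eqref{H} holds strictly. Then all smooth initial data for \eqref{main} have a global smooth solution.

If the data are also compactly supported, then
\begin{equation}
|u(t,r)|\,\leq\,\frac{C\,r}{1+|t|}
\label{decay}
\end{equation}
with $C$ depending on the solution, and $u$ scatters. That is, $u/r$ approaches a radial free wave on $\mathbb{R}^{5+1}$, as $t\to\pm\infty$, in $\dot H^s\times\dot H^{s-1}(\mathbb{R}^5)$ for all $1\leq s\leq 2$.
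\end{theorem}

The strongest earlier result for general large data is conditional:

\begin{theorem}
(\cite{DL}) Let $d=3$ and $g=\sin$ or $g=\sinh$. If $(u/r,u_t/r)$ is bounded in $\dot H^{3/2}\times\dot H^{1/2}(\mathbb{R}^5)$ on its maximal interval of existence, then $u$ is global and scatters.
\end{theorem}

For the targets in Theorem \ref{reg}, boundedness of this critical norm is part of the conclusion.

\begin{remark}
Condition \eqref{P} holds for the paraboloid $x_{d+1}=|x|^2/2$ in Euclidean space, where
\[
(g')^2=\frac{1}{1+g^2},\qquad (g^2)''=\frac{2}{(1+g^2)^2}.
\]
More generally, it holds for every smooth convex graph $x_{d+1}=H(|x|)$ with $H'(\rho)/\rho$ nonincreasing. For $d=3$, \eqref{H} holds strictly whenever $2\leq (g^2)''\leq C<6$. An example is
\[
(g')^2=2-\frac{1}{1+g^2},\qquad (g^2)''=4-\frac{2}{(1+g^2)^2},
\]
which is a complete manifold with negative sectional curvatures.
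\end{remark}

Next, let $\mathcal{H}$ be the space of radial pairs in $\dot H^1\times L^2(\mathbb{R}^d)$. Under \eqref{H} we have $|f(u)|\lesssim|u|$, so Hardy's inequality shows that $\mathcal{E}$ is comparable to the square of the norm of $\mathcal{H}$. A \emph{weak solution} on an interval $I$ is a function with $(u,u_t)\in L^\infty_{loc}(I;\mathcal{H})$ which solves \eqref{main} in the sense of distributions on $I\times\mathbb{R}^d$. Such a solution is weakly continuous in time, so it has initial data. We impose no energy inequality.

\begin{theorem}\label{gwp}
Let $d\geq3$ and assume \eqref{H}. For all data in $\mathcal{H}$ there is a weak solution on $\mathbb{R}$, and it is the only weak solution with these data on any interval containing $0$. It conserves the energy and belongs to $C(\mathbb{R};\mathcal{H})$. The map from data to solutions is continuous from $\mathcal{H}$ to $C([-T,T];\mathcal{H})$ for every $T>0$.
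\end{theorem}

Finally, the lower bound in \eqref{P} is sharp for regularity, and Theorem \ref{reg} does not extend to all dimensions.

\begin{theorem}\label{sharp}
In each of the following cases, some smooth compactly supported data for \eqref{main} develop a singularity in finite time.

(i) $d=3$, and $g$ is constant for large $u$. For every $\varepsilon>0$, there is such a $g$ with $-\varepsilon\leq (g^2)''\leq 2$.

(ii) $d\geq 8$, for a suitable $g$ satisfying \eqref{P}.
\end{theorem}

\begin{remark}
In case (ii), Theorem \ref{gwp} still applies. The solution loses its smoothness, but it has exactly one continuation of finite energy, and no energy is lost.
\end{remark}

\begin{remark}
A Lipschitz bound on $f$ does not by itself prevent singularities, because $r^{-2}$ scales like the wave operator. For $\mathbb{S}^3$ one has $-2\leq (g^2)''\leq 2$, and there is collapse. The theorems thus depend on obtaining exact constants in two scale-invariant estimates.
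\end{remark}

The first estimate is a maximum principle. We view \eqref{main} as an evolution along outgoing light cones, as Christodoulou \cite{Ch} did for the self-gravitating scalar field. For a flat target, a certain second order expression $\Psi$ is constant along incoming rays; it is the quantity behind the Newman--Penrose constants \cite{NP}. We show that, under \eqref{P}, the supremum of $r|\Psi|$ over an outgoing cone cannot increase. This monotone quantity has the scaling of the equation, and it takes over the role that the energy cannot play.

The second estimate is a sharp spacetime inequality for the wave operator with an inverse-square potential. It controls the linearized equation for every potential whose values lie in the range \eqref{H}, with no assumption on its time dependence. Weighted $L^2$ bounds of this general type go back to Kato \cite{Ka}; see \cite{BPST} for inverse-square potentials. The use of a one-sided bound on the real part of the resolvent is modeled on the circle criterion of control theory \cite{Za}. The inequality gives uniqueness at once. When \eqref{H} holds strictly, it also lets us follow the scheme of \cite{GR1,GR2} with a critical quantity in place of the energy: that quantity does not concentrate, so $u$ is continuous, and the maximum principle then gives regularity.

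\section{Notations, identities, and basic estimates}

By time reversal, we only consider $t\geq0$. We write $A\lesssim B$ for $A\leq CB$.

We start with $d=3$. The function $\psi=u/r$ solves
\begin{equation}
\psi_{tt}-\Delta_{\mathbb{R}^5}\psi\,=\,\mathcal{N},\qquad \mathcal{N}=\frac{2u-f(u)}{r^3}.
\label{five}
\end{equation}
Since $f$ is odd and $f'(0)=2$, $\mathcal{N}$ is a smooth function of $(x,\psi)$. Away from $r=0$, \eqref{main} is a one-dimensional wave equation with a Lipschitz nonlinearity, and no singularity forms there. The standard local theory therefore gives a maximal smooth solution on an interval $[0,T)$, with the following property:
\begin{equation}
\begin{gathered}
\text{if $T<\infty$, then $u$ extends smoothly to $\{t=T,\ r>0\}$,}\\
\text{and $u/r$ is unbounded near $(T,0)$.}
\end{gathered}
\label{cont}
\end{equation}

We use the coordinates
\[
\xi=t-r,\qquad \eta=t+r,\qquad \sigma=\eta-\xi=2r,
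\]
and we set
\[
A=\partial_\eta(\sigma u),\qquad \Psi=\partial_\eta A+\frac{2A}{\sigma}=\frac{1}{\sigma^2}\,\partial_\eta(\sigma^2A),\qquad h=\sigma\Psi .
\]
For a smooth solution, $A=O(\sigma)$, and $\Psi$ is continuous up to the axis $\sigma=0$. Equation \eqref{main} becomes
\begin{equation}
\partial_\xi A=-\frac{f(u)}{\sigma}.
\label{A}
\end{equation}
Differentiating in $\eta$ and using $\sigma\,\partial_\eta u=A-u$, we obtain
\begin{equation}
\sigma^2\,\partial_\xi\Psi\,=\,\alpha(u)\,(A-u)+\beta(u)\,u,
\label{Psi}
\end{equation}
where
\[
\alpha(u)=2-f'(u),\qquad \beta(u)=2-\frac{f(u)}{u}=\int_0^1\alpha(su)\,ds.
\]
Integrating from the axis along an outgoing ray, we recover $A$ and $u$ from $h$:
\begin{equation}
A=\int_0^1 s\,h(\xi,\xi+s\sigma)\,ds,\qquad u=\int_0^1(1-s)\,h(\xi,\xi+s\sigma)\,ds.
\label{rep}
\end{equation}
Substituting this in \eqref{Psi} gives our first basic estimate,
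\begin{equation}
\sigma^2\,|\partial_\xi\Psi(\xi,\eta)|\,\leq\, n\big(u(\xi,\eta)\big)\sup_{\xi\leq\eta'\leq\eta}|h(\xi,\eta')|,
\label{key}
\end{equation}
with
\[
n(u)=\int_0^1\big|\alpha(u)(2s-1)+\beta(u)(1-s)\big|\,ds.
\]

\begin{lemma}\label{n}
The function $n$ is continuous, and $n(u)\lesssim u^2$ for bounded $u$. If \eqref{P} holds, then $n(u)<1$ for all $u$.
\end{lemma}

\begin{proof}
The first claims hold because $\alpha$ and $\beta$ are smooth, even, and vanish at $0$. Under \eqref{P}, we have $0\leq\alpha\leq2$. As $\beta$ is an average of $\alpha$, it follows that $0\leq\beta<2$, and that $\beta(u)=0$ implies $\alpha(u)=0$.

The function inside the absolute value is affine in $s$, with values $\beta-\alpha$ at $s=0$ and $\alpha$ at $s=1$. If $\beta\geq\alpha$, it is nonnegative, and $n=\beta/2<1$. If $\beta<\alpha$, then $\beta>0$, so $(\alpha-\beta)^2<\alpha(\alpha-\beta)$ and
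\[
n=\frac{\alpha^2+(\alpha-\beta)^2}{2(2\alpha-\beta)}<\frac{\alpha}{2}\leq1. \qedhere
\]
\end{proof}

The second basic estimate is used in all dimensions. For $\nu\geq\frac12$, let $H_\nu$ be the Friedrichs realization on $L^2(0,\infty)$ of
\[
-\partial_r^2+\frac{\nu^2-\frac14}{r^2}.
\]
Let $\mathcal{Q}$ be the completion of $C_c^\infty(0,\infty)$ in the norm $\|w_r\|_{L^2}$. By Hardy's inequality, this norm is equivalent to $\|H_\nu^{1/2}w\|_{L^2}$, and $\|F\|_{\mathcal{Q}^*}\lesssim\|rF\|_{L^2}$. Double integrals below are taken with respect to $dr\,dt$.

\begin{prop}\label{res}
Let $F(t,r)$ be a real function with bounded support and $rF\in L^2$, and let
\[
w(t)=\int_{-\infty}^t\frac{\sin\big((t-s)\sqrt{H_\nu}\big)}{\sqrt{H_\nu}}\,F(s)\,ds.
\]
Then $w/r\in L^2$ and
\begin{equation}
\iint Fw\,+\,\frac{1}{2\nu+1}\iint r^2F^2\,\geq\,0.
\label{pos}
\end{equation}
Equality holds only if $F=0$.
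\end{prop}

\begin{proof}
Let $K$ be the integral operator on $L^2((0,\infty),d\rho/\rho)$ with kernel
\[
\frac{i\pi}{2}\,J_\nu(\rho_<)\,H^{(1)}_\nu(\rho_>),\qquad \rho_<=\min(\rho,\rho'),\quad \rho_>=\max(\rho,\rho').
\]
We have $|J_\nu(\rho)|\lesssim\min(\rho^\nu,\rho^{-1/2})$ for all $\rho$, and $|H_\nu^{(1)}(\rho)|\lesssim\rho^{-1/2}$ for $\rho\geq1$. Thus the part of the kernel with $\rho_>\geq1$ is Hilbert--Schmidt. For $\rho_>\leq1$, the kernel equals
\[
\frac{1}{2\nu}\left(\frac{\rho_<}{\rho_>}\right)^{\nu}\big(1+O(\rho_>)\big).
\]
The error term is again Hilbert--Schmidt. In the variable $\log\rho$, the main term is the compression to a half-line of convolution with $e^{-\nu|x|}/(2\nu)$, which is bounded and nonnegative.

It follows that $K$ is bounded. Its real part $K_0$, with kernel $-\frac\pi2J_\nu(\rho_<)Y_\nu(\rho_>)$, is the sum of a nonnegative and a compact operator. Hence the negative spectrum of $K_0$ consists of eigenvalues.

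Suppose that $K_0z=-z/\kappa$, with $z\neq0$ and $\kappa>0$. Then
\begin{equation}
\zeta(\rho):=K_0z(\rho)=-\frac\pi2\left[Y_\nu(\rho)\int_0^\rho J_\nu\, z\,\frac{d\rho'}{\rho'}+J_\nu(\rho)\int_\rho^\infty Y_\nu\, z\,\frac{d\rho'}{\rho'}\right].
\label{zeta}
\end{equation}
Since $\rho(J_\nu Y_\nu'-J_\nu'Y_\nu)=2/\pi$, we get
\[
-(\rho\partial_\rho)^2\zeta+(\nu^2-\rho^2)\zeta\,=\,z\,=\,-\kappa\zeta.
\]
This is Bessel's equation of order $\mu=\sqrt{\nu^2+\kappa}$. Square integrability at $0$ forces $\zeta$ to be a nonzero multiple of $J_\mu$. On the other hand, \eqref{zeta} gives $\zeta=cY_\nu+o(\rho^{-1/2})$ at infinity. Up to a common factor and lower order terms, $J_\mu$ and $Y_\nu$ behave like
\[
\rho^{-1/2}\cos\left(\rho-\frac{\mu\pi}{2}-\frac\pi4\right)\quad\text{and}\quad \rho^{-1/2}\cos\left(\rho-\frac{(\nu+1)\pi}{2}-\frac\pi4\right).
\]
Therefore $\mu-\nu$ is an odd integer. As $\mu>\nu$, we have $\mu\geq\nu+1$, i.e., $\kappa\geq2\nu+1$. We have shown that
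\begin{equation}
\operatorname{Re}\langle Kz,z\rangle=\langle K_0z,z\rangle\,\geq\,-\frac{\|z\|^2}{2\nu+1},
\label{K0}
\end{equation}
with equality only for multiples of $J_{\nu+1}$.

Now let $\hat F(\omega,r)=\int e^{i\omega t}F\,dt$. For $\omega>0$, define $z_\omega$ by $z_\omega(\omega r)=r^{3/2}\hat F(\omega,r)$. The outgoing resolvent $(H_\nu-(\omega+i0)^2)^{-1}$ has the kernel $\frac{i\pi}{2}\sqrt{rr'}J_\nu(\omega r_<)H_\nu^{(1)}(\omega r_>)$. Hence, for $F\in C_c^\infty(\mathbb{R}\times(0,\infty))$,
\begin{equation}
r^{-1/2}\,\hat w(\omega,r)=(Kz_\omega)(\omega r).
\label{hat}
\end{equation}
By Plancherel's theorem, $\|w/r\|_{L^2}\leq\|K\|\,\|rF\|_{L^2}$. Since $F\mapsto w$ is also continuous from $L^1_t\mathcal{Q}^*$ to $L^\infty_tL^2$, this bound and \eqref{hat} extend by density to the given $F$. Then
\[
\iint Fw=\frac1\pi\int_0^\infty\operatorname{Re}\langle Kz_\omega,z_\omega\rangle\,d\omega,\qquad \iint r^2F^2=\frac1\pi\int_0^\infty\|z_\omega\|^2\,d\omega,
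\]
and \eqref{pos} follows from \eqref{K0}. If equality holds, then $z_\omega$ is a multiple of $J_{\nu+1}$ for almost every $\omega$. But $z_\omega$ has bounded support, so it vanishes.
\end{proof}

We apply this as follows.

\begin{prop}\label{lin}
Let $(w,w_t)\in L^\infty([0,T];\mathcal{Q}\times L^2)$ have bounded support and zero initial data, and let
\[
w_{tt}+H_\nu w+\frac{k(t,r)}{r^2}\,w=F_0,\qquad 0\leq k\leq2\nu+1,\qquad rF_0\in L^2.
\]

(i) If $F_0=0$, then $w=0$.

(ii) If $\varepsilon\leq k\leq2\nu+1-\varepsilon$ with $\varepsilon>0$, then $\|w/r\|_{L^2}\leq C\,\|rF_0\|_{L^2}$, where $C$ depends only on $\nu$ and $\varepsilon$.
\end{prop}

\begin{proof}
Put $F=F_0-kw/r^2$ for $0\leq t\leq T$, and $F=0$ at other times. By Hardy's inequality, $rF\in L^2$. By uniqueness for the linear equation, $w$ agrees on $[0,T]$ with the function in Proposition \ref{res}. With $\kappa=2\nu+1$, inequality \eqref{pos} reads
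\[
\iint k\left(1-\frac k\kappa\right)\frac{w^2}{r^2}\,\leq\,\iint\left[\left(1-\frac{2k}{\kappa}\right)F_0\,w+\frac{r^2F_0^2}{\kappa}\right].
\]
This gives (ii) by the Cauchy--Schwarz inequality. If $F_0=0$, the right side vanishes and the left side is nonnegative. So equality holds in \eqref{pos}, whence $F=0$ and $w=0$.
\end{proof}

\section{Light cone arguments}

We take $d=3$, except in the proof of Theorem \ref{sharp}(ii). Let $u$ be a smooth solution on $[0,T)$, with $T\leq\infty$. For $0\leq\xi_0<T$, we denote
\[
D=\{\xi\geq\xi_0,\ t<T\},\qquad C_0=\{\xi=\xi_0,\ t<T\},\qquad \lambda=1+\eta-\xi_0.
\]

\begin{prop}\label{max}
Suppose that $u(D)$ lies in a closed interval $J$ on which $n<1$, and that
\begin{equation}
|\Psi|\leq \frac{Y_0}{\lambda}\quad\text{on }C_0
\label{data}
\end{equation}
for some finite $Y_0$. Then
\begin{equation}
2\sup_D|u|\,\leq\,\sup_D|h|\,=\,\sup_{C_0}|h|,
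\label{mp}
\end{equation}
and $|u|\lesssim r/\lambda$ on $D$.
\end{prop}

\begin{proof}
For $\xi_0<T'<T$, let $D'$ be the compact set $D\cap\{t\leq T'\}$. With each of its points, $D'$ contains the outgoing segment back to the axis and the incoming segment back to $C_0$. Put
\[
m_0=\sup_{C_0}|h|\leq Y_0,\qquad m=\max_{D'}|h|,\qquad \theta'=\max_{D'}n(u)<1.
\]
Integrating \eqref{key} along an incoming ray from $C_0$, where $\sigma=\sigma_0:=\eta-\xi_0$, we obtain
\[
|h|\,\leq\,\frac{\sigma}{\sigma_0}\,m_0+\left(1-\frac{\sigma}{\sigma_0}\right)\theta' m\,\leq\,\max(m_0,\theta'm).
\]
Hence $m\leq m_0$. Together with \eqref{rep}, this proves \eqref{mp}. In particular, $u(D)$ lies in a compact subset of $J$, so $n(u)\leq\theta$ on all of $D$ for some $\theta<1$.

To improve on this critical bound, we use the weight $y=\sigma/\lambda\in[0,1)$. It increases along outgoing rays in $D$. Along incoming rays, $\lambda$ is constant. Thus, if $\sigma^2|\partial_\xi\Psi|\leq By^\gamma$ with $\gamma>0$, integration from $C_0$ and \eqref{data} give
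\begin{equation}
|h|\leq Y_0\,y+\frac{B}{1-\gamma}\,y^\gamma\quad(\gamma<1),\qquad |h|\leq\left(Y_0+\frac{B}{\gamma-1}\right)y\quad(\gamma>1).
\label{int}
\end{equation}

Choose an irrational $\gamma\in(0,1-\theta)$, and let $Y=\sup_{D'}|h|/y^\gamma$. This is finite, since $h=O(\sigma)$ on $D'$. By \eqref{key} and the monotonicity of $y$, we may take $B=\theta Y$ in \eqref{int}. We get
\[
Y\,\leq\, Y_0+\frac{\theta}{1-\gamma}\,Y,
\]
so $Y$ is bounded independently of $T'$.

Thus $|h|\lesssim y^\gamma$ on $D$. By \eqref{rep} and Lemma \ref{n}, $|u|\lesssim y^\gamma$ and $n(u)\lesssim y^{2\gamma}$. Then \eqref{key} and \eqref{int} give $|h|\lesssim y^{\min(3\gamma,1)}$. After finitely many repetitions of this step, we reach $|h|\lesssim y$, and hence $|u|\lesssim y$.
\end{proof}

The next statement reduces Theorem \ref{reg} to information about the range of $u$. In it, $[0,T)$ is the maximal interval of existence.

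\begin{prop}\label{red}
Assume \eqref{H}. Suppose that, for some $\xi_0\in[0,T)$, the set $u(D)$ lies in a closed interval on which $n<1$. Then $T=\infty$. If the data are compactly supported, then $u$ satisfies \eqref{decay} and scatters.
\end{prop}

\begin{proof}
If $T<\infty$, then $u$ is smooth on the compact closure of $C_0$, by \eqref{cont}. So \eqref{data} holds, and Proposition \ref{max} shows that $u/r$ is bounded near $(T,0)$. This contradicts \eqref{cont}.

Now let the data be supported in $r\leq R$. Conservation of energy gives
\begin{equation}
|u|\leq(2\mathcal{E}/r)^{1/2},\qquad \|\nabla_{t,x}\psi(t)\|_{L^2(\mathbb{R}^5)}\lesssim\mathcal{E}^{1/2}.
\label{en}
\end{equation}
Consider the strip $-R\leq\xi\leq\xi_0$ for large $\eta$. There $\sigma\approx\eta$ and $u$ is bounded, while $A$ and $\Psi$ vanish on $\xi=-R$. By \eqref{A}, $A$ is bounded in the strip, and then \eqref{Psi} gives $|\Psi|\lesssim\eta^{-2}$. Thus \eqref{data} holds. Proposition \ref{max} yields \eqref{decay} for $\xi\geq\xi_0$. For $\xi\leq\xi_0$ and large $t$, \eqref{decay} follows from \eqref{en}, because $r\geq t-\xi_0$.

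In particular, $u$ is bounded, and the nonlinearity in \eqref{five} satisfies
\[
|\mathcal{N}|\lesssim|\psi|^3,\qquad |\nabla\mathcal{N}|\lesssim\psi^2\left(|\nabla\psi|+\frac{|\psi|}{r}\right).
\]
We know that $\|\psi(t)\|_{L^\infty}\lesssim(1+t)^{-1}$. By \eqref{en} and the inequalities of Sobolev and Hardy on $\mathbb{R}^5$,
\[
\|\mathcal{N}\|_{L^2}\lesssim\|\psi\|_{L^\infty}^{4/3}\|\psi\|_{L^{10/3}}^{5/3}\lesssim(1+t)^{-4/3},\qquad \|\nabla\mathcal{N}\|_{L^2}\lesssim(1+t)^{-2}.
\]
Hence $\mathcal{N}\in L^1([0,\infty);H^1(\mathbb{R}^5))$, and scattering for $1\leq s\leq2$ follows from Duhamel's formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg} under \eqref{P}]
By Lemma \ref{n}, $n<1$ on all of $\mathbb{R}$. So Proposition \ref{red} applies with $\xi_0=0$.
\end{proof}

We now show what goes wrong beyond \eqref{P}.

\begin{proof}[Proof of Theorem \ref{sharp}]
(i) To obtain an example with the stated bounds, take an even function $\varphi\in C_c^\infty(\mathbb{R})$ with $-\varepsilon\leq\varphi\leq2$ and $\int\varphi=0$, such that $\varphi=2$ near $0$, $\varphi\geq0$ on $[0,1]$, and $\varphi\leq0$ on $[1,\infty)$. Define $g$ by $(g^2)''=\varphi$, with $g(u)=u$ near $0$. Then $g^2$ is nondecreasing on $[0,\infty)$ and eventually constant.

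For any $g$ as in (i), there are $u_*>0$ and $B$ such that $f(u)=0$ for $u\geq u_*$ and $|f|\leq B$ everywhere. Let $M=2u_*+4B+2$. We take the data $(u_0,0)$, where $u_0\in C_c^\infty(0,\infty)$, $0\leq u_0\leq M$, and $u_0=M$ on $[\frac13,1]$. Suppose that the solution is smooth for $0\leq t\leq1$. Integrating \eqref{A}, we find
\begin{equation}
\sigma u(\xi,\eta)=\eta\,u_0(\eta)-\xi\,u_0(|\xi|)-\int_{|\xi|}^{\eta}\int_{-\eta'}^{\xi}\frac{f(u(\xi',\eta'))}{\eta'-\xi'}\,d\xi'\,d\eta'.
\label{duh}
\end{equation}

Let $G=\{0\leq t<1,\ \eta\leq1,\ \sigma\geq1-\eta\}$. Since $\sigma\leq2\eta$, we have $\eta\geq\frac13$ in $G$. Hence $u=M$ on $G\cap\{t=0\}$, and the first two terms on the right of \eqref{duh} add up to at least $M\sigma/2$ in $G$.

Let $(\xi,\eta)\in G$, and assume that $u\geq u_*$ at all earlier points of $G$. Then only points with $\eta'-\xi'<1-\eta'$ contribute to the integral in \eqref{duh}. At these points $1-\eta'\leq1-\eta+\sigma\leq2\sigma$. So the integral is at most
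\[
B\int_\xi^\eta\log\frac{2\sigma}{\eta'-\xi}\,d\eta'=(1+\log2)\,B\sigma\,\leq\,2B\sigma,
\]
and $u(\xi,\eta)\geq M/2-2B=u_*+1$. By continuity in $t$, we conclude that $u\geq u_*$ throughout $G$. But $G$ contains the ray $\eta=1$, which ends at $(t,r)=(1,0)$, where $u=0$. This is a contradiction.

(ii) For $g=\sin$, equation \eqref{main} has the solution
\[
u(t,r)=2\arctan\frac{r}{\sqrt{d-2}\,(1-t)}
\]
of Bizo\'n and Biernat \cite{BB}, which is singular at $(1,0)$. In the cone $r\leq1-t$, it takes values in $[0,u_1]$, where $u_1=2\arctan\big((d-2)^{-1/2}\big)$. For $d\geq8$, we have $u_1<\pi/4$. Take an even cutoff $0\leq\chi\leq1$ which equals $1$ on $[0,u_1]$ and is supported in $(-\frac\pi4,\frac\pi4)$. Define $g$ by $(g^2)''=2\chi(u)\cos2u$, with $g=\sin$ on $[0,u_1]$. Then \eqref{P} holds, and the function above solves \eqref{main} for this $g$ inside the cone. It remains to cut off its data outside $r\leq1$ and use finite speed of propagation.
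\end{proof}

\section{Spacetime arguments}

We first prove well-posedness, for any $d\geq3$.

\begin{proof}[Proof of Theorem \ref{gwp}]
\emph{Uniqueness.} Let $u_1$ and $u_2$ be weak solutions on $[0,T]$ with the same data, and put $w=r^{(d-1)/2}(u_1-u_2)$. Then $(w,w_t)\in L^\infty([0,T];\mathcal{Q}\times L^2)$ and
\[
w_{tt}+H_\nu w+\frac{k}{r^2}\,w=0,\qquad k=\frac{(d-2)^2}{4}+\int_0^1f'\big(su_1+(1-s)u_2\big)\,ds-\nu^2.
\]
Condition \eqref{H} says that $0\leq k\leq2\nu+1$. On each region $r\geq\delta>0$, this is a one-dimensional wave equation with a bounded potential and zero data. So $w=0$ for $r>t$, and Proposition \ref{lin}(i) gives $w=0$.

\emph{Existence.} Replace $r^{-2}$ by $(r^2+\delta^2)^{-1}$ in the nonlinearity of \eqref{main}. By Hardy's inequality, the new nonlinearity is globally Lipschitz from $\dot H^1$ to $L^2$. There is thus a global solution $u^\delta$ with the given data. It conserves the correspondingly modified energy, which is at most $\mathcal{E}[u](0)$.

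Hence $(u^\delta,u^\delta_t)$ is bounded in $L^\infty(\mathbb{R};\mathcal{H})$, and $u^\delta_{tt}$ is bounded in $L^\infty(\mathbb{R};\dot H^{-1})$. Along a sequence $\delta\to0$, the pair converges weakly in $\mathcal{H}$, locally uniformly in $t$, and $u^\delta$ converges strongly in $L^2_{loc}$. Also,
\[
\int_{|x|<\rho}\frac{|f(u^\delta)|}{|x|^2}\,dx\,\lesssim\,\rho^{(d-2)/2}\,\|\nabla u^\delta\|_{L^2}.
\]
So the nonlinear terms converge as distributions, and the limit $u$ is a weak solution. By weak lower semicontinuity and Fatou's lemma, $\mathcal{E}[u](t)\leq\mathcal{E}[u](0)$ for all $t$.

The same construction, started at time $t$, must reproduce $u$ by uniqueness. This gives the opposite inequality, so the energy is conserved.

\emph{Continuity.} Let the data of $u_j$ converge in $\mathcal{H}$ to those of $u$, and let $t_j\to t$. The compactness argument just given, together with uniqueness, shows that $(u_j,\partial_tu_j)(t_j)$ converges weakly to $(u,u_t)(t)$. The energies converge, because they are conserved and $\mathcal{E}$ is continuous on $\mathcal{H}$. Each of the three terms in $\mathcal{E}$ is weakly lower semicontinuous, so each of them converges. Hence the convergence is strong. Taking $u_j=u$ gives continuity in time, and the general case gives locally uniform continuity in the data.
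\end{proof}

We return to $d=3$ and prove the continuity statement needed for the rest of Theorem \ref{reg}.

\begin{prop}\label{ctn}
Let $d=3$, and let \eqref{H} hold strictly. Let $u$ be a smooth solution with compactly supported data, on its maximal interval $[0,T)$. If $T<\infty$, then $u(t,r)\to0$ as $(t,r)\to(T,0)$. If $T=\infty$, then $\sup_r|u(t,r)|\to0$ as $t\to\infty$.
\end{prop}

\begin{proof}
The hypothesis implies that $c_1\leq f'\leq6$ for some $c_1>0$. We regard $u$ as a radial function on $\mathbb{R}^3$.

\emph{Step 1: a critical bound.} Let $\chi(t)$ be a smooth function which vanishes near $t=0$ and equals $1$ for $t\geq t_1$, where $0<t_1<T$. Differentiating \eqref{main} in time, we see that $w=r\chi u_t$ solves
\[
w_{tt}+H_\nu w+\frac{k}{r^2}\,w=F_0,\qquad k=\frac14+f'(u)-\nu^2,\qquad F_0=r\,(2\chi'u_{tt}+\chi''u_t).
\]
The source $F_0$ is bounded and compactly supported. We apply Proposition \ref{lin}(ii) on $[0,T']$ and let $T'\to T$. This gives
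\begin{equation}
\int_0^T\int_{\mathbb{R}^3}\frac{u_t^2}{|x|^2}\,dx\,dt\,<\,\infty.
\label{crit}
\end{equation}
This integral is invariant under the scaling of \eqref{main}.

\emph{Step 2: nonconcentration.} Radial free waves $v$ on $\mathbb{R}^{3+1}$ satisfy
\[
\big\|\,|x|^{-1}v\,\big\|_{L^2(\mathbb{R}^{3+1})}\lesssim\|(v,v_t)(0)\|_{\dot H^{1/2}\times\dot H^{-1/2}}.
\]
Indeed, $rv=\Phi(t+r)-\Phi(t-r)$, and both sides are comparable to $\|\Phi\|_{\dot H^{1/2}(\mathbb{R})}$.

Now $u_t$ solves the wave equation on $\mathbb{R}^{3+1}$ with the source $-f'(u)u_t/|x|^2$. By \eqref{crit}, the product of this source with $|x|$ lies in $L^2([0,T)\times\mathbb{R}^3)$. Let $S(t)$ be the free propagator. The dual of the estimate above shows that $S(-t)(u_t,u_{tt})(t)$ converges in $\dot H^{1/2}\times\dot H^{-1/2}$ as $t\to T$.

Fix $\varepsilon>0$, and approximate the limit by radial data with Fourier transforms in $C_c^\infty(\mathbb{R}^3\setminus\{0\})$. We obtain a radial free wave $Z$ with Schwartz data such that, for all $t$ close enough to $T$,
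\[
u_{tt}(t)=\Delta Z(t)+q(t),\qquad \|q(t)\|_{\dot H^{-1/2}}\leq\varepsilon.
\]

\emph{Step 3: continuity.} Fix such a time $t$. The function
\[
U(r)=\frac13\int_0^\infty\frac{\min(r,s)}{\max(r,s)^2}\,q(s)\,s^2\,ds
\]
solves $-\Delta U+2U/r^2=q$. Up to a constant, $U(r)$ is the pairing of $q$ with $r^{-1}\Gamma(x/r)$, where $\Gamma(x)=\min(|x|,|x|^{-2})$ belongs to $H^1(\mathbb{R}^3)$. The $\dot H^{1/2}$ norm of $r^{-1}\Gamma(\cdot/r)$ does not depend on $r$. Hence $\|U\|_{L^\infty}\lesssim\varepsilon$.

Let $P=-\Delta+c/r^2$, where $c=f(u)/u\in[c_1,6]$. Equation \eqref{main} reads $Pu=-u_{tt}$, and so
\begin{equation}
P(u+U)=-\Delta Z+\frac{(c-2)\,U}{r^2}.
\label{ell}
\end{equation}
Choose $\gamma\in(0,1)$ with $\gamma(1+\gamma)\leq c_1/2$. Then
\[
P1\geq \frac{c_1}{r^2},\qquad P\,r^{\pm\gamma}\geq\frac{c_1}{2}\,r^{\pm\gamma-2}.
\]
Consequently, a radial function $p\in C^2(0,\infty)$ which is bounded above and satisfies $Pp\leq0$ is nonpositive. To see this, note that $p-\delta(r^\gamma+r^{-\gamma})$ tends to $-\infty$ at both ends and cannot have a positive maximum, for any $\delta>0$.

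If $T<\infty$, then $|\Delta Z|\leq C_Z\,r^{\gamma-2}$ for $0\leq t\leq T$. Comparing $\pm(u+U)$ with a combination of $1$ and $r^\gamma$, we deduce from \eqref{ell} that
\[
|u(t,r)|\,\lesssim\,\varepsilon+C_Z\,r^\gamma.
\]
If $T=\infty$, we rewrite \eqref{ell} as $P(u+U-Z)=\big((c-2)U-cZ\big)/r^2$ and compare with a constant. This gives
\[
|u(t,r)|\,\lesssim\,\varepsilon+\|Z(t)\|_{L^\infty},
\]
and the last term tends to $0$ as $t\to\infty$. In both cases the implicit constant depends only on $c_1$. Since $\varepsilon$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg} when \eqref{H} holds strictly]
If a solution is singular at $(T,0)$, then cutting off its data outside $r\leq T+1$ does not change it near that point. So we may assume that the data are compactly supported.

By Lemma \ref{n}, there is $\delta>0$ such that $n<1$ on $[-\delta,\delta]$. By Proposition \ref{ctn}, we have $|u|\leq\delta$ on $\{\xi\geq\xi_0,\ t<T\}$ if $\xi_0$ is close enough to $T$, whether $T$ is finite or infinite. Proposition \ref{red} now gives $T=\infty$, the bound \eqref{decay}, and scattering.
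\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} G. S. Adkins and C. R. Nappi, \emph{Stabilization of chiral solitons via vector mesons}, Phys. Lett. B \textbf{137} (1984), 251--256.

\bibitem{BB} P. Bizo\'n and P. Biernat, \emph{Generic self-similar blowup for equivariant wave maps and Yang--Mills fields in higher dimensions}, Comm. Math. Phys. \textbf{338} (2015), 1443--1450.

\bibitem{BD} A. Bonk and R. Donninger, \emph{Future stability of large-data wave maps in energy-supercritical dimensions}, arXiv:2603.01924.

\bibitem{BPST} N. Burq, F. Planchon, J. G. Stalker, and A. S. Tahvildar-Zadeh, \emph{Strichartz estimates for the wave and Schr\"odinger equations with the inverse-square potential}, J. Funct. Anal. \textbf{203} (2003), 519--549.

\bibitem{CIP} M. Cadiot, A. D. Ionescu, and S. Palasek, \emph{Finite-time blow-up for the real-valued defocusing energy-supercritical NLW}, arXiv:2610.06678.

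\bibitem{CST} T. Cazenave, J. Shatah, and A. S. Tahvildar-Zadeh, \emph{Harmonic maps of the hyperbolic space and development of singularities in wave maps and Yang--Mills fields}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{68} (1998), 315--349.

\bibitem{Ch} D. Christodoulou, \emph{The problem of a self-gravitating scalar field}, Comm. Math. Phys. \textbf{105} (1986), 337--361.

\bibitem{DL} B. Dodson and A. Lawrie, \emph{Scattering for radial, semi-linear, super-critical wave equations with bounded critical norm}, Arch. Ration. Mech. Anal. \textbf{218} (2015), 1459--1529.

\bibitem{DG} R. Donninger and I. Glogi\'c, \emph{On the existence and stability of blowup for wave maps into a negatively curved target}, Anal. PDE \textbf{12} (2019), 389--416.

\bibitem{GNR} D.-A. Geba, K. Nakanishi, and S. G. Rajeev, \emph{Global well-posedness and scattering for Skyrme wave maps}, Commun. Pure Appl. Anal. \textbf{11} (2012), 1923--1933.

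\bibitem{GR1} D.-A. Geba and S. G. Rajeev, \emph{A continuity argument for a semilinear Skyrme model}, arXiv:1005.1095.

\bibitem{GR2} D.-A. Geba and S. G. Rajeev, \emph{Nonconcentration of energy for a semilinear Skyrme model}, arXiv:1006.3470.

\bibitem{Ge} P. Germain, \emph{On the existence of smooth self-similar blowup profiles for the wave map equation}, Comm. Pure Appl. Math. \textbf{62} (2009), 706--728.

\bibitem{Je} U. Jeong, \emph{Stable soliton resolution for the corotational Skyrme model}, arXiv:2611.05352.

\bibitem{Ka} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. \textbf{162} (1966), 258--279.

\bibitem{LR} A. Lawrie and C. Rodriguez, \emph{Conditional stable soliton resolution for a semi-linear Skyrme equation}, Ann. PDE \textbf{5} (2019), Paper No. 15.

\bibitem{Li} D. Li, \emph{Global well-posedness of hedgehog solutions for the $(3+1)$ Skyrme model}, Duke Math. J. \textbf{170} (2021), 1377--1418.

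\bibitem{NP} E. T. Newman and R. Penrose, \emph{New conservation laws for zero rest-mass fields in asymptotically flat space-time}, Proc. Roy. Soc. London Ser. A \textbf{305} (1968), 175--204.

\bibitem{SWZ} F. Shao, D. Wei, and Z. Zhang, \emph{On blow-up for the supercritical defocusing nonlinear scalar wave equation}, arXiv:2610.19757.

\bibitem{Sh} J. Shatah, \emph{Weak solutions and development of singularities of the $SU(2)$ $\sigma$-model}, Comm. Pure Appl. Math. \textbf{41} (1988), 459--469.

\bibitem{SZ1} J. Shatah and A. S. Tahvildar-Zadeh, \emph{Regularity of harmonic maps from the Minkowski space into rotationally symmetric manifolds}, Comm. Pure Appl. Math. \textbf{45} (1992), 947--971.

\bibitem{SZ2} J. Shatah and A. S. Tahvildar-Zadeh, \emph{On the Cauchy problem for equivariant wave maps}, Comm. Pure Appl. Math. \textbf{47} (1994), 719--754.

\bibitem{Si} T. C. Sideris, \emph{Global existence of harmonic maps in Minkowski space}, Comm. Pure Appl. Math. \textbf{42} (1989), 1--13.

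\bibitem{TS} N. Turok and D. Spergel, \emph{Global texture and the microwave background}, Phys. Rev. Lett. \textbf{64} (1990), 2736--2739.

\bibitem{We} X. Wei, \emph{Finite-time blowup for six-dimensional wave maps into a negatively curved target}, arXiv:2611.35933.

\bibitem{Za} G. Zames, \emph{On the input-output stability of time-varying nonlinear feedback systems, Part II}, IEEE Trans. Automat. Control \textbf{11} (1966), 465--476.

\end{thebibliography}

\end{document}
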